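\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Global regularity for the costs $|x-y|^p$]{Global regularity of optimal transport for the costs $|x-y|^p$ via entropic regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\neq 2$ the cost $|x-y|^p$ violates the Ma--Trudinger--Wang condition, and the known regularity results for its optimal maps are partial or perturbative. We prove that if the source is log-convex and the target is log-concave with respect to the same Gaussian measure, then the optimal map is globally Lipschitz for every $1<p<\infty$, with the sharp dimension-free constant $p/(2\sqrt{p-1})$. For $p\neq2$, continuity may fail as soon as the two curvature bounds cross. For Monge's cost in the plane, under a growth condition, the monotone optimal map is a homeomorphism. The proof adapts the entropic argument of Fathi, Gozlan and Prod'homme to show that the Kantorovich potentials are convex for every convex cost.
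\end{abstract}

\maketitle

\section{Introduction}

Our goal is to prove global regularity of optimal transport maps on $\R^d$ for the costs $|x-y|^p$. When $1<p<\infty$, two absolutely continuous probability measures $\mu,\nu$ with finite $p$-th moments are related by a unique optimal map \cite{GM96}. For $p=2$ its regularity is described by Caffarelli's theory \cite{Caf92,Caf00}. For $p\neq 2$ and $d\geq2$ the condition of Ma, Trudinger and Wang \cite{MTW05} fails, and Loeper \cite{Loe09} showed that smooth positive densities can then have a discontinuous optimal map. The problem is therefore to find conditions on the \emph{measures} that force continuity. It was raised for Gaussian and log-concave data by Warren \cite{War11}, and for Monge's cost $p=1$ by Colombo and Indrei \cite{CI14}.

We show that the hypothesis of Caffarelli's contraction theorem is such a condition. Let $\mu=e^{-V}dx$ and $\nu=e^{-W}dx$ be probability measures, with $V:\R^d\to\R$ and $W:\R^d\to\R\cup\{+\infty\}$. The hypothesis is that, for some positive definite quadratic form $q(x)=\frac12\langle Qx,x\rangle$,
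\begin{equation}\tag{H}\label{H}
q-V\quad\text{and}\quad W-q\quad\text{are convex.}
\end{equation}
It implies that $\nu$ has moments of all orders.

\begin{thm}\label{thm:main}
Let $1<p<\infty$. Assume \eqref{H} and that $\mu$ has a finite $p$-th moment. Let $T$ be the optimal map from $\mu$ to $\nu$ for the cost $|x-y|^p$.
\begin{enumerate}
\item The map $T$ is Lipschitz on $\R^d$, with constant $L_p=\dfrac{p}{2\sqrt{p-1}}$.
\item If $V$ and $W$ are finite and smooth, then $T$ is smooth, with invertible differential, on the open set $\{x:T(x)\neq x\}$.
\item If $d\geq2$, the constant $L_p$ cannot be lowered, even for pairs of Gaussian measures.
\end{enumerate}
\end{thm}

Since $L_2=1$, Item (1) contains Caffarelli's contraction theorem. The source can be any convolution $\rho*\mathcal N(0,Q^{-1})$ with a finite $p$-th moment. The target can be $\mathcal N(m,Q^{-1})$ conditioned on any convex body, and no $c$-convexity of the support is required. The theorem also covers any two nondegenerate Gaussian measures with $\mathrm{Cov}(\nu)\leq \mathrm{Cov}(\mu)$.

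For the quadratic cost, a dilation of the target extends the contraction theorem to the class $\nabla^2V\leq\beta I$, $\nabla^2W\geq\alpha I$, for all $\alpha,\beta>0$. For every other exponent, continuity holds throughout this class if and only if $\beta\leq\alpha$. One implication is Theorem \ref{thm:main}, and the other is our second result.

\begin{thm}\label{thm:threshold}
Let $d\geq2$, $p\in(1,\infty)\setminus\{2\}$ and $0<\alpha<\beta$. Let $\nu_\delta$ be the measure $\mathcal N(0,\alpha^{-1}I)$ conditioned on the cylinder $\{y_2^2+\dots+y_d^2\leq\delta^2\}$. For all small $\delta>0$, the optimal map from $\mathcal N(0,\beta^{-1}I)$ to $\nu_\delta$ for the cost $|x-y|^p$ has no continuous version.
\end{thm}

For $p=1$ optimal maps are not unique. The natural one is monotone along each transport ray \cite{CFM02,TW01}. We obtain its continuity in the plane.

\begin{thm}\label{thm:monge}
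Let $d=2$ and assume \eqref{H} with $W$ finite. Suppose that $V(x)\geq a|x|$ and $W(x)-V(x)\geq a|x|$ for some $a>0$ and all large $|x|$. Then the monotone optimal map from $\mu$ to $\nu$ for the cost $|x-y|$ is a homeomorphism of $\R^2$.
\end{thm}

Without the Ma--Trudinger--Wang condition, optimal maps for smooth nondegenerate costs are regular outside a closed null set \cite{DPF15,CF17}. Regularity everywhere was obtained when the problem is a small perturbation of a quadratic one. This includes power costs with distant supports or with $p$ near $2$ \cite{CGN14}, and Gaussian measures restricted to balls with a nearly Euclidean cost \cite{War11}. To our knowledge, Theorem \ref{thm:main} is the first result for $p\neq2$ that needs neither smallness nor symmetry. For $p=1$, Fragal\`a, Gelli and Pratelli \cite{FrGP05} proved continuity in the plane for disjoint compact convex supports. In general the monotone map need not be Lipschitz, even for smooth positive densities \cite{LSW14,CI14}. In Theorem \ref{thm:monge} both measures have full support.

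Our method comes from the proof of the contraction theorem by Fathi, Gozlan and Prod'homme \cite{FGP20}. They regularize the problem by an entropy and observe that the resulting fixed point equation preserves convexity, by Pr\'ekopa's theorem in one half-step and by H\"older's inequality in the other. This argument was developed in \cite{CP23,GS25}. Other extensions and proofs of the contraction theorem appear in \cite{DPS25,AF26,Bid26,Gwo26,Goz26}. All these works concern the quadratic cost. Our starting point is that the Ornstein--Uhlenbeck kernel of \cite{FGP20} can be replaced by $e^{-c(x-y)/\ep}$ for an \emph{arbitrary convex} function $c$. Letting $\ep\to0$ gives convex Kantorovich potentials, so that the optimal map is a proximal map.

Section \ref{sec:main} presents the regularized problem and the convexity theorems, and derives the Lipschitz bound. The remaining proofs are in Section \ref{sec:proofs}.

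\section{Entropic regularization of convex costs and main results}\label{sec:main}

\subsection{Entropic potentials and their zero-noise limit}\label{sec:entropic}

In this subsection $c:\R^d\to\R$ is $\Lambda$-Lipschitz and $\nu$ has compact support $K$. For $\ep>0$ define
\begin{align*}
\mathcal A_\ep u(x)&=-\ep\log\int e^{-(u(y)+c(x-y))/\ep}\,\nu(dy),\\
\mathcal B_\ep\phi(y)&=\ep\log\int e^{(\phi(x)-c(x-y))/\ep}\,\mu(dx).
\end{align*}
If $u\in C(K)$, then $\mathcal A_\ep u-c$ is bounded. If $\phi-c$ is bounded, then $\mathcal B_\ep\phi$ is finite. Both $\mathcal A_\ep u$ and $\mathcal B_\ep \phi$ are then $\Lambda$-Lipschitz. We call $(\phi_\ep,u_\ep)$ a pair of \emph{entropic potentials} if
\[
\phi_\ep=\mathcal A_\ep u_\ep\quad\text{on }\R^d\qquad\text{and}\qquad u_\ep=\mathcal B_\ep\phi_\ep\quad\text{on }K.
\]
These equations say that
\[
\pi_\ep(dxdy)=e^{(\phi_\ep(x)-u_\ep(y)-c(x-y))/\ep}\,\mu(dx)\nu(dy)
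\]
is a coupling of $\mu$ and $\nu$. We fix $y_0\in K$ and normalize by $u_\ep(y_0)=0$. The next lemma is a simple case of known convergence results, see \cite{NW22}. Its proof is recalled in Section \ref{sec:proofs}.

\begin{lem}\label{lem:limit}
Along a sequence $\ep\to0$, the functions $u_\ep$ converge uniformly on $K$ to a function $u$, and $\pi_\ep$ converges weakly to a coupling $\pi$ of $\mu$ and $\nu$. For every $(x,y)$ in the support of $\pi$, the point $y$ minimizes $u+c(x-\cdot)$ on $K$.
\end{lem}

\subsection{Convex costs under Caffarelli's hypothesis}

Let $\mathcal T_c(\mu,\nu)$ be the infimum of $\E\,c(X-Y)$ over $X\sim\mu$ and $Y\sim\nu$. Write $\eta\leq_{cx}\nu$ if $\int f\,d\eta\leq\int f\,d\nu$ for all convex $f$. The central result is the following.

\begin{thm}\label{thm:convex}
Assume \eqref{H}. Let $p\geq1$, let $\mu$ have a finite $p$-th moment, and let $c$ be convex with $0\leq c(z)\leq C(1+|z|^p)$. There exist a proper lower semicontinuous convex function $u$ and an optimal coupling $(X,Y)$ for $\mathcal T_c(\mu,\nu)$ such that
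\begin{equation}\label{eq:subdiff}
\partial c(X-Y)\cap\partial u(Y)\neq\emptyset\qquad\text{almost surely.}
\end{equation}
The function $\phi(x)=\inf_y\{u(y)+c(x-y)\}$ is finite and convex, and $\phi(X)=u(Y)+c(X-Y)$ almost surely. Moreover
\begin{equation}\label{eq:cx}
\mathcal T_c(\mu,\nu)\leq\mathcal T_c(\mu,\eta)\qquad\text{for all }\eta\leq_{cx}\nu .
\end{equation}
\end{thm}

For $c=|\cdot|^2$, inequality \eqref{eq:cx} is the one proved in \cite{FGP20}, and it characterizes contractive Brenier maps \cite{GJ20}. We take Theorem \ref{thm:convex} for granted and deduce the Lipschitz bound.

\begin{proof}[Proof of Theorem \ref{thm:main}, Item (1)]
Let $c(z)=|z|^p/p$. For each $x$, the function $u+c(x-\cdot)$ is strictly convex and coercive on its domain. Its unique minimizer $T(x)$ is characterized by $\nabla c(x-T(x))\in\partial u(T(x))$. By \eqref{eq:subdiff}, $T$ is the optimal map.

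Fix $x,x'$ and put $z=x-T(x)$, $z'=x'-T(x')$ and $v=T(x)-T(x')$. We may assume $v\neq0$ and $z\neq z'$. With $z_t=z'+t(z-z')$,
\[
\nabla c(z)-\nabla c(z')=A(z-z'),\qquad A=\int_0^1\nabla^2c(z_t)\,dt .
\]
The eigenvalues of $\nabla^2c(z)$ are $|z|^{p-2}$ and $(p-1)|z|^{p-2}$. Hence those of $A$ lie between $m$ and $(p-1)m$, where $m=\int_0^1|z_t|^{p-2}dt$ is positive, and finite because $p>1$. It follows that $(A-m)(A-(p-1)m)\leq0$. This gives Kantorovich's inequality
\[
pm\,\langle Av,v\rangle\geq|Av|^2+(p-1)m^2|v|^2\geq2m\sqrt{p-1}\,|Av|\,|v| .
\]
By monotonicity of $\partial u$, we have $\langle A(x-x'-v),v\rangle\geq0$. Therefore
\[
|x-x'|\,|Av|\geq\langle Av,v\rangle\geq L_p^{-1}|Av|\,|v|,
\]
that is, $|v|\leq L_p|x-x'|$.
\end{proof}

It may help to see why the curvature of the cost plays no role. Convolution with a log-concave kernel preserves log-concavity. The functions $f$ for which $fe^q$ is log-convex form a class that is stable under translations and sums, hence under convolution with \emph{any} kernel. So neither half-step needs a quantitative bound on $\nabla^2c$. Hypothesis \eqref{H} says that dividing $e^{-V}$ by a function of the first class gives one of the second, and that dividing $e^{-W}$ by a function of the second class gives one of the first. For the quadratic cost, a related use of translations appears in \cite{Goz26}. The precise statement is as follows.

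\begin{thm}\label{thm:entropic}
Assume \eqref{H}, with $\nu$ compactly supported, and let $c$ be convex and Lipschitz. For every $\ep>0$ there are entropic potentials $(\phi_\ep,u_\ep)$ such that $\phi_\ep$ and $u_\ep+\ep q$ are convex.
\end{thm}

We prove this in Section \ref{sec:proofs}. Theorem \ref{thm:convex} follows from it by two passages to the limit.

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Suppose first that $c$ is Lipschitz and that $\nu$ has compact support $K$, which is convex. By Theorem \ref{thm:entropic}, the limit $u$ in Lemma \ref{lem:limit} is convex. Extend it by $+\infty$ outside $K$. If $(X,Y)\sim\pi$, then $Y$ minimizes $u+c(X-\cdot)$. Since $c$ is finite, the sum rule for subdifferentials gives \eqref{eq:subdiff}.

In general, let $c_n(z)=\inf_{z'}\{c(z')+n|z-z'|\}$. This function is convex and Lipschitz, and it equals $c$ on any given ball when $n$ is large. Let $\nu_n$ be $\nu$ conditioned on the ball of radius $n$. The pair $(\mu,\nu_n)$ satisfies \eqref{H}, so the first step provides $u_n$ and $(X_n,Y_n)$. Let $\Xi_n$ be the element of least norm of $\partial c_n(X_n-Y_n)\cap\partial u_n(Y_n)$.

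Since $\partial c$ is locally bounded, the triples $(X_n,Y_n,\Xi_n)$ are tight. A subsequence converges in law to a triple $(X,Y,\Xi)$ with $X\sim\mu$, $Y\sim\nu$ and $\Xi\in\partial c(X-Y)$. Each point in the support of $(Y,\Xi)$ is a limit of points in the supports of $(Y_n,\Xi_n)$. This support is therefore cyclically monotone. By Rockafellar's theorem \cite[Theorem 24.8]{Roc70}, $\Xi\in\partial u(Y)$ for a proper lower semicontinuous convex $u$. This proves \eqref{eq:subdiff}.

By \eqref{eq:subdiff}, $\phi(X)=u(Y)+c(X-Y)$ almost surely. The convex function $\phi$ is less than $+\infty$ everywhere and finite somewhere, so it is finite. The growth of $c$ gives $|\Xi|\leq C'(1+|X-Y|^{p-1})$. For $y_1$ in the domain of $u$ we have $u(Y)\leq u(y_1)+\langle\Xi,Y-y_1\rangle$, and $u$ has an affine minorant. Hence $u(Y)$ and $\phi(X)$ are integrable. Finally, if $X'\sim\mu$ and $Y'\sim\eta\leq_{cx}\nu$, then
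\[
\E\,c(X'-Y')\geq\int\phi\,d\mu-\int u\,d\eta\geq\int\phi\,d\mu-\int u\,d\nu=\E\,c(X-Y).
\]
Taking $\eta=\nu$ shows that $(X,Y)$ is optimal, and the general case is \eqref{eq:cx}.
\end{proof}

We end this section with some comments on scope. The proof of Item (1) applies to any $C^2$ cost with $\lambda_1I\leq\nabla^2c\leq\lambda_2I$ and $\lambda_1>0$, and gives the constant $(\lambda_1+\lambda_2)/(2\sqrt{\lambda_1\lambda_2})$. For $p=1$, Theorem \ref{thm:convex} gives a convex Kantorovich potential in every dimension. However, we do not prove continuity of the monotone map when $d\geq3$. The mass balance along a ray is then a single equation for $d-1$ principal curvatures, and our planar argument no longer applies. We also do not know the best constant in Item (1) when $Q$ is required to be the identity.

\section{Proofs}\label{sec:proofs}

\subsection{The fixed point argument}

We use the setting of Section \ref{sec:entropic}, with $c$ convex, and we assume \eqref{H}. The following lemma replaces the invariance of convexity under the Ornstein--Uhlenbeck scheme of \cite{FGP20}.

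\begin{lem}\label{lem:key}\
\begin{enumerate}
\item If $u\in C(K)$ and $u+\ep q$ is convex, then $\mathcal A_\ep u$ is convex.
\item If $\phi$ is convex and $\phi-c$ is bounded, then $\mathcal B_\ep\phi+\ep q$ is convex.
\end{enumerate}
\end{lem}

\begin{proof}
We have
\[
e^{-\mathcal A_\ep u(x)/\ep}=\int_K\exp\Big(-\frac{(u+\ep q)(y)}{\ep}-(W-q)(y)-\frac{c(x-y)}{\ep}\Big)dy .
\]
The integrand is log-concave in $(x,y)$ and $K$ is convex. Item (1) is thus Pr\'ekopa's theorem on marginals of log-concave functions \cite{Pre73}.

For Item (2), substitute $x=y+z$ and use $q(y)=q(y+z)-\langle Qy,z\rangle-q(z)$:
\[
e^{\mathcal B_\ep\phi(y)/\ep+q(y)}=\int\exp\Big(\frac{\phi(y+z)}{\ep}+(q-V)(y+z)-\langle Qy,z\rangle\Big)e^{-q(z)-c(z)/\ep}\,dz .
\]
For each $z$ the integrand is log-convex in $y$. By H\"older's inequality, so is the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropic}]
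Let $\mathcal C$ be the set of $\Lambda$-Lipschitz functions $u$ on $K$ such that $u(y_0)=0$ and $u+\ep q$ is convex. It is a compact convex subset of $C(K)$ containing $0$. The map $\mathcal B_\ep\mathcal A_\ep$ is monotone and commutes with the addition of constants, so it is $1$-Lipschitz for the uniform norm. By Lemma \ref{lem:key}, the continuous map $u\mapsto\mathcal B_\ep\mathcal A_\ep u-\mathcal B_\ep\mathcal A_\ep u(y_0)$ sends $\mathcal C$ into itself.

Schauder's theorem gives $u_\ep\in\mathcal C$ and $\lambda\in\R$ such that $\mathcal B_\ep\mathcal A_\ep u_\ep=u_\ep+\lambda$ on $K$. The function $\phi_\ep=\mathcal A_\ep u_\ep$ is convex. The marginals of the corresponding measure $\pi_\ep$ are $\mu$ and $e^{\lambda/\ep}\nu$. They have the same mass, so $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
The convergent subsequence exists by the theorems of Arzel\`a--Ascoli and Prokhorov. Since $K$ is the support of $\nu$, Laplace's method gives $\phi_\ep\to\phi:=\min_{y\in K}\{u(y)+c(\cdot-y)\}$. The convergence is locally uniform because the $\phi_\ep$ are $\Lambda$-Lipschitz. If $\phi(x)<u(y)+c(x-y)$, then the density of $\pi_\ep$ with respect to $\mu\otimes\nu$ tends to $0$ uniformly near $(x,y)$. Hence $(x,y)$ is not in the support of $\pi$.
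\end{proof}

\subsection{Smoothness and the best constant}

From now until Section \ref{sec:monge}, $c(z)=|z|^p/p$ with $1<p<\infty$.

\begin{proof}[Proof of Theorem \ref{thm:main}, Item (2)]
The convex function $\phi$ is touched from above at $x$ by $u(T(x))+c(\cdot-T(x))$. Hence $\phi$ is $C^1$, with $\nabla\phi(x)=\nabla c(x-T(x))$. On $U=\{x:T(x)\neq x\}$, both $\nabla\phi$ and $A(x)=\nabla^2c(x-T(x))>0$ are locally Lipschitz. Almost everywhere on $U$,
\[
0\leq\nabla^2\phi\leq A\qquad\text{and}\qquad A-\nabla^2\phi=A\,DT .
\]
The optimal plan is also induced by a map from $\nu$ to $\mu$ \cite{GM96}, so $T$ is injective on a set of full measure. The area formula then gives
\begin{equation}\label{eq:MA}
\log\det(A-\nabla^2\phi)=\log\det A+W\circ T-V\qquad\text{a.e. on }U,
\end{equation}
and the right-hand side is locally Lipschitz. Consequently, on each ball compactly contained in $U$, the matrix $N=A-\nabla^2\phi$ satisfies $r^{-1}I\leq N\leq rI$ for some $r\geq1$. For such matrices, $\log\det N$ equals
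\[
G(N)=\min\{\mathrm{tr}(BN)-d-\log\det B:\ r^{-1}I\leq B\leq rI\},
\]
and $G$ is concave and uniformly elliptic on all symmetric matrices.

Thus $\phi$ is a $W^{2,\infty}$ solution, and hence a viscosity solution, of a convex uniformly elliptic equation with Lipschitz dependence on $x$. By the Evans--Krylov theorem and Caffarelli's perturbation theorem \cite[Theorems 6.6 and 8.1]{CC95}, such solutions have locally H\"older continuous second derivatives. Since $T(x)=x-(\nabla c)^{-1}(\nabla\phi(x))$, equation \eqref{eq:MA} is a smooth elliptic equation for $\phi$ on $U$. Schauder estimates give $\phi\in C^\infty(U)$, and $DT=A^{-1}N$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Item (3)]
Let $e,e'$ be orthonormal and let $Q=I+(p-2)e\otimes e=\nabla^2c(e)$. For a symmetric matrix $0<M\leq I$, set
\[
S=Q^{-1/2}MQ^{1/2},\qquad\mu=\mathcal N(0,Q^{-1}),\qquad\nu=S_\#\mu=\mathcal N(0,Q^{-1/2}M^2Q^{-1/2}).
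\]
Then $\mu$ and any translate of $\nu$ satisfy \eqref{H}. Let $T_R$ be the optimal map from $\mu$ to the translate of $\nu$ by $-Re$. The map $S_R=T_R+Re$ sends $\mu$ to $\nu$. It is optimal for the cost
\[
R^{2-p}\big(c(Re+z)-c(Re)-\langle\nabla c(Re),z\rangle\big),\qquad z=x-y,
\]
which tends to $\frac12\langle Qz,z\rangle$ locally uniformly as $R\to\infty$.

The maps $S_R$ are $L_p$-Lipschitz and all send $\mu$ to $\nu$, so a subsequence converges locally uniformly. The limit sends $\mu$ to $\nu$ and is cyclically monotone for the limiting quadratic cost. The same is true of $S$, because $QS$ is symmetric and positive. By uniqueness, the limit is $S$. Any admissible constant is therefore at least $\|S\|$. Let $M$ tend to $w\otimes w$, where $w=(e+e')/\sqrt2$. Then
\[
\|S\|^2\to|Q^{-1/2}w|^2\,|Q^{1/2}w|^2=\frac{p}{2(p-1)}\cdot\frac p2=L_p^2 .\qedhere
\]
\end{proof}

\subsection{Discontinuity beyond the threshold}

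The example is in the spirit of those in \cite{MTW05,Loe09}, and of the study of one-dimensional targets in \cite{CMP17}.

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Dilating both measures, we may assume $\beta=1$ and $\sigma=\alpha^{-1/2}>1$. Write points as $(s,w)\in\R\times\R^{d-1}$. Suppose that the optimal maps $T_n$ are continuous along a sequence $\delta_n\to0$. The graph of $T_n$ is then the support of the optimal plan, so any two of its points satisfy
\begin{equation}\label{eq:mono}
c(x-y)+c(x'-y')\leq c(x-y')+c(x'-y).
\end{equation}
Let $\tau_n$ be the first coordinate of $T_n$. By uniqueness, $T_n$ commutes with the reflection $s\mapsto-s$, so $\tau_n(0,w)=0$. Applying \eqref{eq:mono} to a point and its reflection gives $\tau_n(s,w)\geq0$ for $s\geq0$.

Along a subsequence, the graphs converge in the Kuratowski sense to a closed set $\Gamma$, which satisfies \eqref{eq:mono}. The target points of $\Gamma$ lie on the first axis, and we identify them with real numbers. We may also assume that the plans converge to the law of a pair $(X,Y)$. This pair belongs to $\Gamma$ almost surely, with $X=(X_1,X')\sim\mathcal N(0,I)$ and $Y\sim\mathcal N(0,\sigma^2)$.

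\emph{Step 1: for all $w$ and $t\geq0$ there is $s\geq0$ with $((s,w),t)\in\Gamma$.}
Choose $((s^*,w^*),t^*)\in\Gamma$ with $t^*>t$, and let $R>0$. If $\tau_n(R,w)\leq t$ for infinitely many $n$, then $((R,w),t')\in\Gamma$ for some $t'\in[0,t]$. By \eqref{eq:mono},
\[
c(R-t',w)-c(R-t^*,w)\leq c(s^*-t',w^*)-c(s^*-t^*,w^*).
\]
As $R\to\infty$, the left side tends to $+\infty$ uniformly in $t'\in[0,t]$, while the right side stays bounded. So for some $R$ we have $\tau_n(R,w)>t$ for all large $n$. By continuity, $\tau_n(s_n,w)=t$ for some $s_n\in[0,R]$. Any cluster point of $(s_n)$ proves the claim.

\emph{Step 2: a lower bound on $s$.}
Let $((s,w),t)\in\Gamma$ with $t>0$ and $w\neq0$. Given $w'$ and $t'\in[0,t)$, take $s'\geq0$ with $((s',w'),t')\in\Gamma$. By \eqref{eq:mono} and convexity,
\[
c(t-s,w)-c(t'-s,w)\leq c(t-s',w')-c(t'-s',w')\leq c(t,w')-c(t',w').
\]
Divide by $t-t'$ and let $t'\uparrow t$:
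\[
\big((t-s)^2+|w|^2\big)^{\frac p2-1}(t-s)\leq\big(t^2+|w'|^2\big)^{\frac p2-1}\,t .
\]
If $p<2$, let $|w'|\to\infty$ to get $s\geq t$. If $p>2$, take $w'=0$ to get $s\geq t-t^{p-1}|w|^{2-p}$. In both cases $s\geq m(t,w)$, for an explicit function with $m(t,w)/t\to1$ as $t\to0$.

\emph{Step 3: conclusion.}
Fix $t>0$. On the event $\{Y>t\}$, take $s\geq0$ with $((s,X'),t)\in\Gamma$. Since $c(\cdot,X')$ is strictly convex, \eqref{eq:mono} forces $X_1\geq s$. Hence $X_1\geq m(t,X')_+$ almost surely on this event. Since $X_1$ and $Y$ are symmetric,
\[
\PP(0<Y\leq t)\geq\PP\big(0<X_1<m(t,X')_+\big).
\]
Divide by $t$ and let $t\to0$. As $X_1$ and $X'$ are independent, Fatou's lemma gives $1/\sigma\geq1$, a contradiction.
\end{proof}

\subsection{Monge's cost in the plane}\label{sec:monge}

We use the mass balance along transport rays, as in \cite{EG99,FrGP05}. The new input is that the rays are the normals of a single convex curve.

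\begin{proof}[Proof of Theorem \ref{thm:monge}]
Let $\omega=e^{-V}-e^{-W}$, a continuous function with exponential decay and integral zero. Since $W-V$ is convex and coercive, $D=\{\omega<0\}$ is a nonempty bounded open convex set, and $\omega>0$ outside $\overline D$.

\emph{Step 1: the potential is a signed distance.}
Apply Theorem \ref{thm:convex} with $c=|\cdot|$. The function $\phi$ is convex, $1$-Lipschitz and at most $u$. Hence
\begin{equation}\label{eq:ray}
\phi(X)-\phi(Y)=|X-Y|\qquad\text{almost surely,}
\end{equation}
and $\phi$ maximizes $\int\psi\,\omega\,dx$ among $1$-Lipschitz functions $\psi$.

Let $Z$ be the set where $\phi$ is differentiable with $|\nabla\phi|<1$. By \eqref{eq:ray}, $X=Y$ whenever one of the two points is in $Z$. Thus $\omega=0$ almost everywhere on $Z$, so $Z$ is a null set. By convexity and approximation, every $x$ admits a unit vector $\theta$ such that $\phi(x+t\theta)=\phi(x)+t$ for all $t\geq0$.

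The function $\min_{y\in\overline D}\{\phi(y)+|\cdot-y|\}$ is $1$-Lipschitz, at least $\phi$, and equal to $\phi$ on $\overline D$. By maximality it equals $\phi$ everywhere. Add a constant so that $\max_{\overline D}\phi=-1$. Then $K_0=\{\phi\leq-1\}$ is compact and convex, and $\phi=-1+\mathrm{dist}(\cdot,K_0)$ outside $K_0$. It follows that $\Sigma=\{\phi=0\}$ is a closed convex $C^{1,1}$ curve and that $\phi$ is the signed distance to $\Sigma$.

\emph{Step 2: mass balance.}
For $b\in\Sigma$, let $\theta(b)$ be the outer unit normal and let $\kappa(b)$ be the curvature, defined almost everywhere. Put
\[
\ell(b)=\max\{l\geq0:\phi(b-l\theta(b))=-l\}.
\]
The function $\ell$ is bounded, upper semicontinuous and at least $1$. The disc of radius $\ell(b)$ tangent to $\Sigma$ at $b$ lies in $\{\phi\leq0\}$, so $0\leq\kappa\leq1/\ell$ wherever $\kappa$ exists.

The map $\Psi(b,t)=b+t\theta(b)$ sends the closed set $E=\{(b,t):t\geq-\ell(b)\}$ properly onto $\R^2$. Two distinct points of $E$ have the same image only if both are \emph{endpoints}, meaning that $t=-\ell(b)$. The map $\Psi$ is locally Lipschitz with Jacobian $1+t\kappa(b)$, and the images of the endpoints form a null set.

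By \eqref{eq:ray}, $X$ and $Y$ have the same coordinate $b$, and the coordinate $t$ of $Y$ is at most that of $X$. By the area formula, for almost every $b$,
\[
\int_{-\ell(b)}^{r}\omega(\Psi(b,t))\,(1+t\kappa(b))\,dt\leq0\qquad\text{for all }r>-\ell(b),
\]
with equality for $r=+\infty$. Call such points $b$ \emph{good}. Taking $r$ close to $-\ell(b)$ shows that the endpoint of a good ray lies in $\overline D$.

Say that $(l,k)$ is \emph{balanced at} $b$ if $l\geq1$, $0\leq k\leq1/l$, $\Psi(b,-l)\in\overline D$ and
\[
\int_{-l}^\infty\omega(\Psi(b,t))\,(1+tk)\,dt=0 .
\]
This is a closed condition on $(b,l,k)$. The pair $(\ell(b),\kappa(b))$ is balanced at each good $b$. For a balanced pair the ray meets $D$. By convexity, $\omega\circ\Psi(b,\cdot)$ is then negative on some interval $(-l,t_1)$ and positive on $(t_1,\infty)$.

We claim that two pairs balanced at the same $b$, with $l\leq l'$ and $k'\leq k$, are equal. The ratio $\varrho(t)=(1+tk')/(1+tk)$ is nonincreasing on $(-l,\infty)$. Writing $\omega$ for $\omega(\Psi(b,t))$, we have
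\[
0=\int_{-l'}^{-l}\omega\,(1+tk')\,dt+\int_{-l}^\infty\omega\,(1+tk)\big(\varrho(t)-\varrho(t_1)\big)\,dt .
\]
Both terms are nonpositive. The first vanishes only if $l=l'$, and the second only if $k=k'$. This proves the claim. In other words, among the pairs balanced at $b$, $k$ is a strictly increasing function of $l$.

\emph{Step 3: $\ell$ and $\kappa$ are continuous.}
Fix $b_0\in\Sigma$. Let $\mathcal L$ be the set of cluster points of $(\ell(b),\kappa(b))$ as $b\to b_0$ through good points. It is nonempty and compact, and its elements are balanced at $b_0$. By Step 2, one element $(l_+,k_+)$ maximizes both coordinates. Moreover $l_+\leq\min(\ell(b_0),1/k_+)$. We show that
\begin{equation}\label{eq:cut}
\liminf_{b\to b_0}\ell(b)\geq\min(\ell(b_0),1/k_+).
\end{equation}

Otherwise there are $b_n\to b_0$ and $\lambda$ with $\ell(b_n)<\lambda<\min(\ell(b_0),1/k_+)$. Let $x_n=\Psi(b_n,-\lambda)$, and let $b_n'$ be a nearest point of $\Sigma$ to $x_n$. For large $n$, $x_n$ lies inside $\Sigma$ and $|x_n-b_n'|<\lambda$. The only nearest point to $\Psi(b_0,-\lambda)$ is $b_0$, so $b_n'\to b_0$. The second derivative of $\frac12|b-x_n|^2$ with respect to arclength is $1-\kappa(b)\langle b-x_n,\theta(b)\rangle$. Since $\lambda k_+<1$, it is positive almost everywhere on a fixed short arc around $b_0$, for large $n$. Both $b_n$ and $b_n'$ are critical points on this arc, so $b_n=b_n'$. This contradicts $|x_n-b_n|=\lambda$ and proves \eqref{eq:cut}.

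By \eqref{eq:cut}, every element of $\mathcal L$ has first coordinate $l_+$, so $\mathcal L=\{(l_+,k_+)\}$. Hence $\kappa(b)\to k_+$ through good points, and $\Sigma$ has curvature $k_+$ at $b_0$. In particular $k_+\leq1/\ell(b_0)$, and \eqref{eq:cut} now says that $\ell$ is lower semicontinuous at $b_0$. As $b_0$ was arbitrary, $\ell$ and $\kappa$ are continuous on $\Sigma$, and $(\ell(b),\kappa(b))$ is balanced at every $b$.

\emph{Step 4: the map.}
For $(b,t)\in E$, define $\tau(b,t)$ by
\[
\int_{-\ell(b)}^{\tau(b,t)}e^{-W(\Psi(b,r))}(1+r\kappa(b))\,dr=\int_{-\ell(b)}^{t}e^{-V(\Psi(b,r))}(1+r\kappa(b))\,dr .
\]
By the balance condition, $\tau(b,\cdot)$ is an increasing bijection of $[-\ell(b),\infty)$, and $\tau(b,t)\leq t$. By Step 3, $(b,t)\mapsto(b,\tau(b,t))$ is a homeomorphism of $E$, and it fixes the endpoints. Since $\Psi$ is a proper continuous surjection, it is a quotient map. The formula $T(\Psi(b,t))=\Psi(b,\tau(b,t))$ therefore defines a homeomorphism of $\R^2$.

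By the area formula, $T_\#\mu=\nu$. Since $\phi(x)-\phi(T(x))=|x-T(x)|$ for all $x$, the map $T$ is optimal, and it is monotone along each ray by construction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF26} B. Ammari and A. Figalli, \emph{A dimension-free interpolation of Caffarelli's contraction theorem}, arXiv:2605.24443.

\bibitem{Bid26} A. Bidoia, \emph{Global estimates on the Brenier map}, arXiv:2605.23731.

\bibitem{Caf92} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. 5 (1992).

\bibitem{Caf00} L. A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000); erratum, 225 (2002).

\bibitem{CC95} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

\bibitem{CFM02} L. A. Caffarelli, M. Feldman and R. J. McCann, \emph{Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs}, J. Amer. Math. Soc. 15 (2002).

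\bibitem{CGN14} L. A. Caffarelli, M. d. M. Gonz\'alez and T. Nguyen, \emph{A perturbation argument for a Monge--Amp\`ere type equation arising in optimal transportation}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{CF17} S. Chen and A. Figalli, \emph{Partial $W^{2,p}$ regularity for optimal transport maps}, J. Funct. Anal. 272 (2017).

\bibitem{CP23} S. Chewi and A.-A. Pooladian, \emph{An entropic generalization of Caffarelli's contraction theorem via covariance inequalities}, C. R. Math. Acad. Sci. Paris 361 (2023).

\bibitem{CMP17} P.-A. Chiappori, R. J. McCann and B. Pass, \emph{Multi-to one-dimensional optimal transport}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{CI14} M. Colombo and E. Indrei, \emph{Obstructions to regularity in the classical Monge problem}, Math. Res. Lett. 21 (2014); arXiv:1311.5868.

\bibitem{DPF15} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. IH\'ES 121 (2015).

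\bibitem{DPS25} G. De Philippis and Y. Shenfeld, \emph{Optimal transport maps, majorization, and log-subharmonic measures}, Ann. H. Lebesgue 8 (2025).

\bibitem{EG99} L. C. Evans and W. Gangbo, \emph{Differential equations methods for the Monge--Kantorovich mass transfer problem}, Mem. Amer. Math. Soc. 137 (1999).

\bibitem{FGP20} M. Fathi, N. Gozlan and M. Prod'homme, \emph{A proof of the Caffarelli contraction theorem via entropic regularization}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{FrGP05} I. Fragal\`a, M. S. Gelli and A. Pratelli, \emph{Continuity of an optimal transport in Monge problem}, J. Math. Pures Appl. 84 (2005).

\bibitem{GM96} W. Gangbo and R. J. McCann, \emph{The geometry of optimal transportation}, Acta Math. 177 (1996).

\bibitem{Goz26} N. Gozlan, \emph{Presenting a proof of Caffarelli's contraction theorem via convex-order projections}, arXiv:2612.13123.

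\bibitem{GJ20} N. Gozlan and N. Juillet, \emph{On a mixture of Brenier and Strassen theorems}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem{GS25} N. Gozlan and M. Sylvestre, \emph{Global regularity estimates for optimal transport via entropic regularisation}, arXiv:2501.11382.

\bibitem{Gwo26} M. Gw\'o\'zd\'z, \emph{Caffarelli estimates under Lipschitz perturbations}, arXiv:2609.04052.

\bibitem{LSW14} Q.-R. Li, F. Santambrogio and X.-J. Wang, \emph{Regularity in Monge's mass transfer problem}, J. Math. Pures Appl. 102 (2014).

\bibitem{Loe09} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009).

\bibitem{MTW05} X.-N. Ma, N. S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{NW22} M. Nutz and J. Wiesel, \emph{Entropic optimal transport: convergence of potentials}, Probab. Theory Related Fields 184 (2022).

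\bibitem{Pre73} A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) 34 (1973).

\bibitem{Roc70} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{TW01} N. S. Trudinger and X.-J. Wang, \emph{On the Monge mass transfer problem}, Calc. Var. Partial Differential Equations 13 (2001).

\bibitem{War11} M. Warren, \emph{Regularity for a log-concave to log-concave mass transfer problem with near Euclidean cost}, arXiv:1007.3890.

\end{thebibliography}

\end{document}
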